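\documentclass{amsart}

\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks, linkcolor=blue, citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Ad}{\operatorname{Ad}}

\title[Invariant subalgebras of noncommutative Poisson boundaries]{A short proof of the classification of invariant subalgebras of noncommutative Poisson boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be an irreducible lattice in a connected center-free semisimple real Lie group $G$ whose simple factors all have real rank at least two, and let $P$ be a minimal parabolic subgroup. Zhou proved that a $\Gamma$-invariant von Neumann subalgebra of $L^\infty(G/P)\rtimes\Gamma$ is a crossed product $L^\infty(G/Q)\rtimes\Lambda$ as soon as it meets $L^\infty(G/P)$ or $L(\Gamma)$ non-trivially. We give a short proof. Both cases come down to one fact: the weak$^*$ orbit closure of a non-zero bounded function on a Poisson boundary contains a non-zero constant. In a separate last section we remove the hypothesis on the intersections, which proves the conjecture of Amrutam and Hartman for these lattices.
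\end{abstract}

\maketitle

\section{Introduction}

Throughout, $G$ is a connected semisimple real Lie group with trivial center, each of whose simple factors has real rank at least two. We fix an irreducible lattice $\Gamma<G$, a minimal parabolic subgroup $P<G$ and a maximal compact subgroup $K<G$. For $P\leq Q\leq G$, the space $G/Q$ carries its $K$-invariant probability measure $\nu_Q$, and we regard $L^\infty(G/Q)$ as a subalgebra of $L^\infty(G/P)$. The group $\Gamma$ acts on the noncommutative Poisson boundary $L^\infty(G/P)\rtimes\Gamma$ by $\sigma_g=\Ad u_g$, where the $u_g$ are the canonical unitaries. We are interested in the unital von Neumann subalgebras $M$ that are invariant under this action.

The invariant subalgebras contained in $L^\infty(G/P)$ are described by Margulis' factor theorem \cite{Mar91}. Those contained in $L(\Gamma)$ were determined by Kalantar and Panagopoulos \cite{KP23}, using the noncommutative Nevo--Zimmer theorem of Boutonnet and Houdayer \cite{BH21}. Those containing $L(\Gamma)$ are described by the noncommutative factor theorem; see \cite{BH23}.

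Amrutam and Hartman \cite[Theorem 1.2]{AH24} treated the invariant subalgebras between $L^\infty(G/Q)$ and $L^\infty(G/Q)\rtimes\Gamma$ for $Q\neq G$. They conjectured that the crossed products $L^\infty(G/Q)\rtimes\Lambda$ with $\Lambda\lhd\Gamma$ exhaust all invariant subalgebras. The analogous problem for trace-preserving actions is studied in \cite{ADJS26}.

Our main purpose is to give a short proof of the following theorem of Zhou.

\begin{letterthm}[{\cite[Theorem A]{Zho26}}]\label{thmA}
Let $M$ be a $\Gamma$-invariant von Neumann subalgebra of $L^\infty(G/P)\rtimes\Gamma$. If $M\cap L(\Gamma)\neq\C1$ or $M\cap L^\infty(G/P)\neq\C1$, then
\[
  M=L^\infty(G/Q)\rtimes\Lambda
\]
for some parabolic subgroup $P\leq Q\leq G$ and some normal subgroup $\Lambda\lhd\Gamma$.
\end{letterthm}

From now on, $M$ denotes a $\Gamma$-invariant von Neumann subalgebra of $L^\infty(G/P)\rtimes\Gamma$, and $E$ is the canonical conditional expectation onto $L^\infty(G/P)$. We keep Zhou's division into two cases. It rests on the following weak form of \cite[Lemma 5.5]{AH24}, which we prove in Section~\ref{sec:main}.

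\begin{lemma}\label{lem:dichotomy}
If $M\cap L^\infty(G/P)=\C1$, then $E(M)=\C1$.
\end{lemma}

The first case is that of a scalar expectation.

\begin{letterthm}[\cite{Zho26}]\label{thmB}
If $E(M)=\C1$ and $L(\Lambda)\subset M$ for a normal subgroup $\{e\}\neq\Lambda\lhd\Gamma$, then $M\subset L(\Gamma)$.
\end{letterthm}

Zhou treats all Fourier coefficients at once, through a measurable field of isometries, and applies metric ergodicity first to the projections and then to the unitaries of auxiliary finite factors. We treat one coefficient at a time. The space $Mu_s^*$ carries a unitary representation of $\Lambda$ which $E$ maps boundedly and equivariantly into $L^\infty(G/P)$, and every such map has scalar range.

\begin{letterthm}[\cite{Zho26}]\label{thmC}
If $D=M\cap L^\infty(G/P)\neq\C1$, then $M=D\rtimes\Lambda$ for a normal subgroup $\Lambda\lhd\Gamma$.
\end{letterthm}

Like Zhou, we use the coefficient spaces $W_s=\{b\in L^\infty(G/P)\mid bu_s\in M\}$ and their supports. Zhou constructs a generator of each $W_s$ and determines its support by \cite[Theorem 1.2]{AH24}. Its phase is then removed by means of a cocycle on $G/P\times_{G/Q}G/P$, the Bruhat decomposition and double ergodicity. We need none of these steps. Commutativity of $L^\infty(G/P)$ gives the untwisted relation $W_sW_t\subset W_{st}$. Together with freeness, this shows that each $W_s$ is invariant under the group $\Lambda=\{t\mid W_t\neq0\}$. A non-zero weak$^*$-closed subspace of $L^\infty(G/P)$ that is invariant under a lattice contains $1$, and so $u_s\in M$ for $s\in\Lambda$.

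The proof of Theorem~\ref{thmA} ends in Section~\ref{sec:main}. Section~\ref{sec:extreme} is a complement and plays no part in that proof. It settles the case that is left as a conjecture in \cite{Zho26}.

\begin{letterthm}\label{thmD}
If $M\cap L^\infty(G/P)=M\cap L(\Gamma)=\C1$, then $M=\C1$. Hence the conclusion of Theorem~\ref{thmA} holds for every $\Gamma$-invariant von Neumann subalgebra.
\end{letterthm}

\subsection*{Notation and quoted results}

Write $A=L^\infty(G/P)$ and $N=A\rtimes\Gamma$, and let $\nu$ be the state on $A$ given by $\nu_P$. The expectation $E:N\to A$ is faithful, normal and $\Gamma$-equivariant. An element $a\in N$ is determined by its Fourier coefficients $a_s=E(au_s^*)$, and $\sum_s|a_s|^2=E(aa^*)$. By Borel density, $\Gamma$ is ICC.

The proof of Theorem~\ref{thmA} uses the following published results. The proof in \cite{Zho26} also depends on (F1)--(F5), and (F6) is a general fact about crossed products.

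\begin{itemize}
\item[(F1)] Every lattice $\Lambda<G$ has a fully supported probability measure $\mu_\Lambda$ with Poisson boundary $(G/P,\nu_P)$ \cite[Theorem 3]{Fur67}. In particular, the Poisson transform is isometric:
\[
  \|f\|_\infty=\sup_{g\in\Lambda}|\nu(\sigma_g(f))|\qquad(f\in A).
\]
\item[(F2)] Non-trivial normal subgroups of $\Gamma$ have finite index, and the $\Gamma$-invariant von Neumann subalgebras of $A$ are the algebras $L^\infty(G/Q)$ with $P\leq Q\leq G$ \cite[Chapter IV]{Mar91}.
\item[(F3)] For $Q\neq G$, the action $\Gamma\curvearrowright G/Q$ is essentially free \cite[Lemma 6.2]{BH21}.
\item[(F4)] Let $\Gamma$ act on a von Neumann algebra $B$ with separable predual and $B^\Gamma=\C1$. Let $\varphi$ be a $\mu_\Gamma$-stationary normal state on $B$. Then either $\varphi$ is invariant, or there are $Q\neq G$ and an equivariant normal unital $*$-embedding $\theta:L^\infty(G/Q)\to B$ with $\varphi\circ\theta=\nu_Q$ \cite[Theorem B]{BH21}.
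\item[(F5)] The $\Gamma$-invariant von Neumann subalgebras of $L(\Gamma)$ are the algebras $L(\Lambda)$ with $\Lambda\lhd\Gamma$ \cite{KP23}.
\item[(F6)] Let $D\subset A$ be a $\Gamma$-invariant von Neumann subalgebra. If all Fourier coefficients of $a\in N$ lie in $D$, then $a\in D\rtimes\Gamma$. This is a consequence of the commutation theorem for crossed products; see \cite[Section 3]{Suz20}. If the coefficients also vanish outside a subgroup $\Lambda$, then $a\in D\rtimes\Lambda$, because $a$ has the same coefficients as its image under the expectation $D\rtimes\Gamma\to D\rtimes\Lambda$.
\end{itemize}

\section{The case of $E(M)=\C1$}

The next lemma is well known. Part (1) expresses the strong approximate transitivity of Poisson boundaries, due to Jaworski \cite{Jaw94}. Part (2) is a linear form of the fact that this property implies metric ergodicity \cite{GW16}.

\begin{lemma}\label{lem:SAT}
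Let $\Lambda\leq\Gamma$ be a subgroup of finite index.
\begin{itemize}
\item[(1)] For $0\neq f\in A$, there are $g_n\in\Lambda$ and a scalar $c\neq0$ with $\sigma_{g_n}(f)\to c1$ weak$^*$. So every non-zero weak$^*$-closed $\Lambda$-invariant subspace of $A$ contains $1$.
\item[(2)] If $\Lambda$ acts unitarily on a Hilbert space $H$ and $\Phi:H\to A$ is a bounded equivariant linear map, then $\Phi(H)\subset\C1$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Take $c\neq0$ in the essential range of $f$, and put $Y_n=\{|f-c|<1/n\}$. By (F1), applied to the indicator function of $Y_n$, there is $g_n\in\Lambda$ with $\nu_P(g_nY_n)>1-1/n$. The bounded sequence $\sigma_{g_n}(f)$ converges to $c1$ in measure, hence weak$^*$.

(2) The closed subspace $H_0=\Phi^{-1}(\C1)$ is invariant, and so is $H_0^\perp$. Suppose that $0\neq\xi\in H_0^\perp$. Then $f=\Phi(\xi)\neq0$. Take $g_n$ and $c$ as in (1), and let $\eta\in H_0^\perp$ be a weak cluster point of $(g_n\xi)$. Then $\Phi(\eta)=c1\neq0$, so $0\neq\eta\in H_0\cap H_0^\perp$, which is absurd.
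\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
By (F2), $\Lambda$ has finite index. Fix $s\in\Gamma$ and put $V=Mu_s^*$. For $h\in\Lambda$, normality gives $hs^{-1}h^{-1}s\in\Lambda$, and hence
\[
  \sigma_h(V)=Mu_{hs^{-1}h^{-1}s}\,u_s^*=V.
\]
Since $VV^*\subset M$ and $E(M)=\C1$, the formula $\langle v,w\rangle1=E(vw^*)$ defines a $\Lambda$-invariant inner product on $V$. As $|E(v)|^2\leq E(vv^*)$, the map $E|_V$ extends to an equivariant contraction from the completion of $V$ into $A$. Lemma~\ref{lem:SAT}(2) gives $E(Mu_s^*)\subset\C1$. This holds for every $s$, so $M\subset L(\Gamma)$ by (F6).
\end{proof}

\section{The case of $M\cap L^\infty(G/P)\neq\C1$}

We use freeness in the following standard form.

\begin{lemma}\label{lem:free}
Let $C\neq\C1$ be a $\Gamma$-invariant von Neumann subalgebra of $A$. If $t\neq e$ and $b\in A$ satisfy $bf=b\sigma_t(f)$ for all $f\in C$, then $b=0$. Consequently, $C'\cap N=A$.
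\end{lemma}

\begin{proof}
By (F2), $C=L^\infty(G/Q)$ with $Q\neq G$. If $f$ is an injective bounded Borel function on $G/Q$, then $f-\sigma_t(f)$ is non-zero almost everywhere by (F3). So $b=0$. For $y\in C'\cap N$ and $f\in C$, comparing coefficients in $fy=yf$ gives $y_tf=y_t\sigma_t(f)$. Hence $y_t=0$ for $t\neq e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Consider the weak$^*$-closed subspaces $W_s=A\cap Mu_s^*$. Since $u_gM=Mu_g$ for all $g\in\Gamma$, we have
\begin{equation}\label{eq:W}
  W_e=D,\qquad W_s^*=W_{s^{-1}},\qquad \sigma_t(W_s)=W_{tst^{-1}},\qquad W_sW_t\subset W_{st}.
\end{equation}
The last relation uses the commutativity of $A$: we have $W_sW_t=W_tW_s\subset Mu_t^*Mu_s^*\subset Mu_{st}^*$.

\smallskip
\emph{Step 1: $a_s\in W_s$ for all $a\in M$ and $s\in\Gamma$.}
This is a familiar averaging argument; compare \cite{CS16,Suz20,Zho26}. Let $\mathcal K$ be the weak$^*$-closed convex hull of $\{vau_s^*v^*\mid v\in\mathcal U(D)\}$. It is compact and lies in the $D$-bimodule $Mu_s^*$, and $E$ is constant on it with value $a_s$. By the Markov--Kakutani theorem, the abelian group $\mathcal U(D)$, acting by conjugation, fixes some $y\in\mathcal K$. By Lemma~\ref{lem:free}, $y\in A$. Hence $a_s=E(y)=y\in W_s$.

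\smallskip
\emph{Step 2: $\Lambda=\{t\in\Gamma\mid W_t\neq0\}$ is a normal subgroup that leaves every $W_s$ invariant.}
For $b\in W_t$, the relations \eqref{eq:W} give
\[
  |b|^2\in D\qquad\text{and}\qquad |b|^2W_s=bW_sb^*\subset W_{tst^{-1}}.
\]
Let $p_t\in D$ be the supremum of the support projections of the elements of $W_t$. The weak$^*$-closed ideal $\{d\in D\mid dW_s\subset W_{tst^{-1}}\}$ of $D$ contains $|b|^2$ for all $b\in W_t$, so it contains $p_t$. Thus
\begin{equation}\label{eq:key}
  p_tW_s\subset W_{tst^{-1}}=\sigma_t(W_s)\qquad(s,t\in\Gamma).
\end{equation}
Taking supports gives $p_tp_s\leq p_{tst^{-1}}=\sigma_t(p_s)$. Since $p_{t^{-1}}=p_t$, the same inequality for the pair $(t^{-1},tst^{-1})$ in place of $(t,s)$ reads $p_t\sigma_t(p_s)\leq p_s$. Therefore $p_tp_s=p_t\sigma_t(p_s)$. It follows that
\[
  p_tf=p_t\sigma_t(f)\qquad(t\in\Gamma,\ f\in C),
\]
where $C$ is the von Neumann algebra generated by all the $p_s$, which is $\Gamma$-invariant. If $C\neq\C1$, then Lemma~\ref{lem:free} gives $p_t=0$ for all $t\neq e$, so $C$ is generated by $p_e=1$, a contradiction. Hence $C=\C1$, and $p_t=1$ for every $t\in\Lambda$.

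In particular, $W_sW_t\neq0$ for $s,t\in\Lambda$, and \eqref{eq:W} shows that $\Lambda$ is a normal subgroup. By \eqref{eq:key}, $W_s\subset\sigma_t(W_s)$ for every $t$ in the group $\Lambda$, so $W_s$ is $\Lambda$-invariant.

\smallskip
\emph{Step 3: conclusion.}
We claim that $1\in W_s$, that is, $u_s\in M$, for all $s\in\Lambda$. This is trivial if $\Lambda=\{e\}$. Otherwise $\Lambda$ has finite index by (F2), and the claim follows from Step 2 and Lemma~\ref{lem:SAT}(1). Hence $D\rtimes\Lambda\subset M$, and $W_s=A\cap M=D$ for $s\in\Lambda$. By Step 1, the Fourier coefficients of every $a\in M$ lie in $D$ and vanish outside $\Lambda$. So $M\subset D\rtimes\Lambda$ by (F6).
\end{proof}

\section{Proof of the main result}\label{sec:main}

\begin{proof}[Proof of Lemma~\ref{lem:dichotomy}]
As in \cite{KP23,AH24}, we apply (F4) to the conjugation action. We first check that
\begin{equation}\label{eq:ergodic}
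  N^\Gamma=\C1.
\end{equation}
If $a\in N^\Gamma$, then $\sigma_g(a_s)=a_{gsg^{-1}}$ and $\sum_s|a_s|^2\leq\|a\|^2$. So $\delta_s\mapsto a_s$ defines a bounded linear map $\ell^2(\Gamma)\to A$ that is equivariant for the conjugation representation. By Lemma~\ref{lem:SAT}(2), the $a_s$ are scalars. They are square summable and constant on conjugacy classes, so $a\in\C1$ because $\Gamma$ is ICC.

Thus (F4) applies to $M$ and the stationary state $\varphi=\nu\circ E|_M$. Suppose that it gives an embedding $\theta:L^\infty(G/Q)\to M$ with $Q\neq G$. For $f\in L^\infty(G/Q)$ and $g\in\Gamma$,
\[
  \nu\bigl(\sigma_g(E(\theta(f)))\bigr)=\varphi\bigl(\theta(\sigma_g(f))\bigr)=\nu(\sigma_g(f)).
\]
So $E(\theta(f))=f$ for all such $f$, by (F1). Expanding the product gives $E\bigl((\theta(f)-f)^*(\theta(f)-f)\bigr)=0$. Hence $f=\theta(f)\in M$, contrary to $M\cap A=\C1$.

Therefore $\varphi$ is invariant. For $a\in M$ this says that $\nu\bigl(\sigma_g(E(a)-\varphi(a)1)\bigr)=0$ for all $g\in\Gamma$, and (F1) gives $E(a)=\varphi(a)1$.
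\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
By (F2), $M\cap A=L^\infty(G/Q)$ for some $P\leq Q\leq G$. If $Q\neq G$, apply Theorem~\ref{thmC}. If $Q=G$, then $E(M)=\C1$ by Lemma~\ref{lem:dichotomy}. In this case the hypothesis and (F5) give $M\cap L(\Gamma)=L(\Lambda)$ with $\{e\}\neq\Lambda\lhd\Gamma$. By Theorem~\ref{thmB}, $M=L(\Lambda)$.
\end{proof}

\section{The extreme case}\label{sec:extreme}

This section uses three further classical facts. First, $\Gamma$ has property (T) \cite[Chapter III]{Mar91}. Second, $N$ is injective, because $\Gamma\curvearrowright G/P$ is amenable \cite{Zim77,Zim84}. The third is the Kov\'acs--Sz\H{u}cs theorem \cite{KS66}: if a group acts on a von Neumann algebra and the supports of the invariant normal states have supremum $1$, then there is a faithful normal conditional expectation onto the fixed-point algebra.

Step 1 below is the argument of \cite[Theorem 1.1]{AH24}, given there for $M\subset L(\Gamma)$. The idea of finding an invariant state on the commutant and then applying property (T) goes back to \cite{KP23}.

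\begin{proof}[Proof of Theorem~\ref{thmD}]
Suppose that $M\neq\C1$. Then $M$ is contained in neither $A$ nor $L(\Gamma)$, and $E(M)=\C1$ by Lemma~\ref{lem:dichotomy}. Represent $N$ on $H=L^2(N,\nu\circ E)$, write $\widehat a\in H$ for the vector given by $a\in N$, and take commutants in $B(H)$. Let $L\subset N$ be the von Neumann algebra generated by $M$ and $L(\Gamma)$. Then $\Gamma$ acts on $M'$ by $\Ad u_g$, with fixed-point algebra $L'$.

\smallskip
\emph{Step 1: $M'$ has an invariant state.}
The algebra $M_1=M'\cap N$ is $\Gamma$-invariant. If $M_1\cap A\neq\C1$, then Lemma~\ref{lem:free} gives $M\subset(M_1\cap A)'\cap N=A$, which is excluded. So $E(M_1)=\C1$ by Lemma~\ref{lem:dichotomy}. By injectivity there is a conditional expectation $\Psi:B(H)\to N$, not necessarily normal. Being $N$-bimodular, it maps $M'$ into $M_1$ and commutes with every $\Ad u_g$. Hence $E\circ\Psi|_{M'}$ is an invariant state.

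\smallskip
\emph{Step 2: there is a faithful normal conditional expectation $F:M'\to L'$.}
By Step 1 and Day's convexity argument, $M'$ has a net of normal states that is asymptotically $\Gamma$-invariant in norm. By the Powers--St{\o}rmer inequality, their representing vectors in the positive cone of the standard form of $M'$ are almost invariant under the canonical implementation of the action. Property (T) gives an invariant unit vector, and hence an invariant normal state on $M'$.

Let $r\neq0$ be the supremum of the supports of all invariant normal states on $M'$. These supports are $\Gamma$-fixed, so $r\in L'$. The set of such states is stable under conjugation by unitaries of $L'$, so $r$ is central in $L'$. Thus $r\in L\cap L'\subset N^\Gamma$, and $r=1$ by \eqref{eq:ergodic}. The Kov\'acs--Sz\H{u}cs theorem now gives $F$.

\smallskip
\emph{Step 3: a contradiction.}
Let $q\in M'$ be the projection onto $\overline{M\widehat1}$, and put $z=F(q)\in L'$. Then $z\geq0$, and $z\neq0$ because $F$ is faithful. For a projection $p\in A$, let $R_p\in N'\subset L'$ be the projection $\widehat a\mapsto\widehat{ap}$. Since $E(M)=\C1$,
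\[
  \langle R_p\widehat a,\widehat b\rangle=\nu(E(b^*a)p)=\nu(p)\langle\widehat a,\widehat b\rangle\qquad(a,b\in M).
\]
That is, $qR_pq=\nu(p)q$. Consequently,
\begin{equation}\label{eq:small}
  \|R_pzR_p\|=\|F(R_pqR_p)\|\leq\|R_pqR_p\|=\|qR_pq\|=\nu(p).
\end{equation}

As $M\not\subset L(\Gamma)$, some element of $M$ has a non-scalar Fourier coefficient, so $E(L)\neq\C1$. By Lemma~\ref{lem:dichotomy} and (F2), $L\cap A=L^\infty(G/Q)$ with $Q\neq G$. This algebra is diffuse, so for every $n$ it contains projections $p_1,\dots,p_n$ with sum $1$ and $\nu(p_i)=1/n$. They commute with $z$, and $R_{p_i}\widehat{p_i}=\widehat{p_i}$. Hence \eqref{eq:small} gives
\[
  \langle z\widehat1,\widehat1\rangle=\sum_{i=1}^n\langle z\widehat{p_i},\widehat{p_i}\rangle\leq\sum_{i=1}^n\nu(p_i)^2=\frac1n.
\]
Therefore $z\widehat1=0$. Since $z\in L'$, we get $z\widetilde q=0$, where $\widetilde q\in L'$ is the projection onto $\overline{L\widehat1}$. But $q\leq\widetilde q$, so $z=F(q\widetilde q)=z\widetilde q=0$, a contradiction.
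\end{proof}

\end{document}
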